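\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}
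\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MHM}{MHM}

\title[Strong rigidity in finite volume]
{On the strong rigidity of locally symmetric spaces of finite volume via Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an irreducible locally symmetric space of non-compact type and finite volume. We show that $M$ has the homotopy type of a normal complex algebraic variety $Y$ if and only if it is Hermitian. If $M$ is Hermitian of dimension $n\geq 2$, then, after conjugating the complex structure on some of its local factors, every homotopy equivalence $Y\to M$ is homotopic to a surjective morphism, and this morphism is an isomorphism when $\dim Y=n$. No condition at infinity is imposed. This extends the theorems of Siu and of Carlson--Toledo to finite volume and to singular varieties.
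\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Let $G=G_1\times\cdots\times G_s$ be a product of connected non-compact simple Lie groups with trivial center, let $D=D_1\times\cdots\times D_s$ be its symmetric space, and let $M=\Gamma\backslash D$ be the quotient by a torsion-free irreducible lattice $\Gamma\subset G$. Suppose first that $M$ is compact. If $D$ is an irreducible Hermitian symmetric domain of dimension at least two, the strong rigidity theorem of Siu \cite{Siu1,Siu2} says that a compact K\"ahler manifold homotopy equivalent to $M$ is biholomorphic to $M$ or to its complex conjugate. Quotients of the polydisc were treated by Jost--Yau \cite{JY1} and Mok \cite{Mok1}. If $D$ is not Hermitian, then no compact K\"ahler manifold is homotopy equivalent to $M$, by Sampson \cite{Sam} and Carlson--Toledo \cite{CT}.

The problem of extending strong rigidity to quotients of finite volume has been studied since the 1980s. Jost--Yau \cite{JY2} considered the ball and Mok \cite{Mok2} the polydisc. In higher rank, Jost--Yau \cite{JY3} worked with varieties whose boundary has codimension at least three, in order to have maps of finite energy. Pluriharmonic maps of infinite energy were later constructed by Jost--Zuo \cite{JZ}, Mochizuki \cite{Moc} and Daskalopoulos--Mese \cite{DM}. To our knowledge, the available results which identify a variety with a non-compact $M$ take the variety to be smooth and require some control at infinity, such as a small boundary or properness of the homotopy equivalence. Without such control two steps of Siu's proof break down, because a map which is not proper has no degree. One does not know that the harmonic map has maximal rank, and one cannot conclude that a holomorphic homotopy equivalence is bijective.

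In this paper we solve the problem for all $M$ and all normal varieties. A \emph{variety} is an integral separated scheme of finite type over $\C$, considered with its analytic topology.

\begin{theorem}\label{thm1}
$M$ has the homotopy type of a normal variety if and only if $D$ is Hermitian.
\end{theorem}

Assume that $D$ is Hermitian, and fix an invariant complex structure on it. For $J\subset\{1,\ldots,s\}$, let $X_J$ be the manifold $M$ with the complex structure conjugated on the factors $D_j$, $j\in J$ (compare \cite{MS}). Each $X_J$ is a smooth quasi-projective variety.

\begin{theorem}\label{thm2}
Let $D$ be Hermitian of complex dimension $n\geq 2$. Let $Y$ be a normal variety and $\alpha:Y\to M$ a homotopy equivalence.
\begin{itemize}
\item[(i)] There are a unique $J$ and a unique morphism $f:Y\to X_J$ homotopic to $\alpha$.
\item[(ii)] The morphism $f$ is surjective and $Rf_*\Q_Y=\Q_{X_J}$. If $Y$ is smooth of dimension $m$, every fiber has the same rational cohomology with compact supports as $\C^{m-n}$.
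\item[(iii)] If $\dim Y\leq n$, or if $Y$ is complete, then $f$ is an isomorphism.
\end{itemize}
\end{theorem}

Thus the $X_J$ are exactly the normal varieties of smallest dimension which are classifying spaces for $\Gamma$. In particular:

\begin{corollary}\label{cor}
Let $D$ be Hermitian of complex dimension at least two. Every normal variety homeomorphic to $M$ is isomorphic to some $X_J$.
\end{corollary}

This covers Hilbert and Siegel modular varieties, modular varieties of orthogonal and exceptional type, and non-arithmetic ball quotients. The passage from a morphism to an isomorphism rests on the following analogue of Whitehead's theorem, in which no homogeneity is assumed. It applies, for instance, to moduli spaces of curves with level structure.

\begin{theorem}\label{thm3}
Let $X$ be a smooth variety carrying a polarizable integral variation of Hodge structure whose period map has discrete fibers. Let $f:Y\to X$ be a morphism of varieties such that
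$$
f^*:H^*(X,\LL)\longrightarrow H^*(Y,f^*\LL)
$$
is bijective for every $\Q$-local system $\LL$ of finite rank. Then $f$ is surjective and $Rf_*\Q_Y=\Q_X$. If $\dim Y\leq\dim X$, or if $f$ is proper, then $f$ is an isomorphism.
\end{theorem}

The product $X_J\times\C$ shows that Theorem \ref{thm2}, (iii) needs the bound on the dimension. The map $(x,y)\mapsto(x,xy)$ of $\C^2$ shows that Theorem \ref{thm3} needs a hypothesis on $X$. Theorem \ref{thm1} fails for reducible algebraic sets, since unions of affine subspaces realize all finite homotopy types.

We deduce Theorem \ref{thm3} from the fact that a non-zero complex of mixed Hodge modules on $X$ has non-zero cohomology after a suitable twist (Theorem \ref{nonvanishing}). On algebraic tori a statement of this kind is due to Gabber--Loeser \cite{GL}. Non-abelian versions of their vanishing theorem are given in \cite{LMW}, and Euler characteristics of perverse sheaves in settings close to ours are studied in \cite{AW,AT}. Among other extensions of Siu's theorem we mention the one to compact singular quotients in \cite{GKP}, and the one to Teichm\"uller space announced in \cite{DM}. Aspherical varieties with nilpotent fundamental group are considered in \cite{Ro}.

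Section \ref{preliminaries} collects the facts on lattices and harmonic bundles that we quote. Section \ref{higgs cohomology} proves the non-vanishing theorem by computing one extreme piece of logarithmic Higgs cohomology, and Section \ref{whitehead} derives Theorem \ref{thm3}. Section \ref{variation} constructs a variation of Hodge structure from a normal variety with fundamental group $\Gamma$. Section \ref{abelian} bounds the rank of its period map when the Hodge type is not the Hermitian one. In Section \ref{final} we compare this bound with the cohomological dimension of $\Gamma$ and prove Theorems \ref{thm1} and \ref{thm2}.

\section{Preliminaries on lattices and harmonic bundles}\label{preliminaries}

Write $\fg=\bigoplus\fg_i$ for the Lie algebra of $G$, $r_i$ for the real rank of $G_i$, and $N=\dim_\R D$. We abbreviate polarizable variation of Hodge structure to VHS. We call $\Gamma$ \emph{exceptional} if $G=PSL_2(\R)$, or if $G=PSL_2(\C)$ and $M$ is not compact.

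\begin{proposition}\label{lattices}
The lattice $\Gamma$ has the following properties.
\begin{itemize}
\item[(i)] Its image in each $G_i$ is dense for the real Zariski topology.
\item[(ii)] If $\Gamma$ is not exceptional, then $H^1(\Gamma,\fg_i)=0$ for all $i$.
\item[(iii)] Its cohomological dimension satisfies $\cd\Gamma\geq N-r_i$ for all $i$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) is Borel's density theorem. Part (ii) is due to Weil \cite{We} for compact $M$ and to Garland--Raghunathan \cite{GR} in rank one; for higher rank see \cite[Ch.~IX]{Ma}.

If $M$ is compact, then $\cd\Gamma=N$. If $M$ is not compact and $G$ has rank one, a cusp subgroup has cohomological dimension $N-1$. In the remaining case $\Gamma$ is arithmetic \cite{Ma}. It comes from an absolutely simple group over a number field $k$, of $k$-rank $r$ say, and $\cd\Gamma=N-r$ by \cite{BS}. Each $G_i$ is obtained from this group at an archimedean place, so $r\leq r_i$.
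\end{proof}

\begin{proposition}\label{varieties}
Let $D$ be Hermitian of complex dimension at least two. Then $X_J$ is quasi-projective, it carries an integral VHS whose period map has discrete fibers, and every holomorphic map from a smooth quasi-projective variety to $X_J$ is algebraic.
\end{proposition}

\begin{proof}
For arithmetic $\Gamma$ the first and third assertions are the theorems of Baily--Borel \cite{BB} and Borel \cite{Bo}. The VHS is given by the adjoint representation of the $\Q$-group defining $\Gamma$. Otherwise $D$ is a ball, and the three assertions are proved in \cite{Mok3}, \cite{BU} and \cite{De} respectively. Note that it suffices to have the VHS on a finite \'etale cover, since one can take its direct image.
\end{proof}

Now let $Z$ be a smooth quasi-projective variety with a normal crossing compactification, and let $(H,\nabla)$ be a flat complex bundle on $Z$. A Hermitian metric $h$ determines a decomposition
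$$
\nabla=d_h+\theta+\theta^\dagger,
$$
where $d_h$ is unitary, $\theta$ is an endomorphism valued $(1,0)$-form, and $\theta^\dagger$ is its adjoint. The metric is \emph{pluriharmonic} if $(H,d_h^{0,1},\theta)$ is a Higgs bundle. It is \emph{tame} if this Higgs bundle has a logarithmic extension to the compactification, and \emph{pure imaginary} if moreover the residues of $\theta$ have purely imaginary eigenvalues. These properties pass to duals and tensor products.

\begin{theorem}[Jost--Zuo \cite{JZ}, Mochizuki \cite{Moc}]\label{harmonic}
A flat bundle on $Z$ has a tame pure imaginary pluriharmonic metric if and only if it is semisimple. The metric is unique up to flat automorphisms.
\end{theorem}

One such metric is an orthogonal sum of metrics on the simple summands, constant on the trivial ones. Hence, for any such metric, global flat sections are annihilated by $d_h$, $\theta$ and $\theta^\dagger$ separately. We also need the following part of Simpson's table \cite[p.~720]{Si1}, applied on a curve transversal to the boundary.

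\begin{proposition}[Simpson]\label{table}
There is a real constant $c_0\neq0$ with the following property. Let $h$ be a tame pluriharmonic metric, and let $\lambda_1,\ldots,\lambda_m$ be the eigenvalues of the residue of $\theta$ along a boundary component. Then the eigenvalues of the local monodromy around that component have absolute values $\exp(c_0\operatorname{Im}\lambda_j)$, $1\leq j\leq m$.
\end{proposition}

\section{Logarithmic Higgs cohomology of high tensor powers}\label{higgs cohomology}

Let $S$ be a smooth quasi-projective variety of dimension $d$, and let $\bar S$ be a smooth projective compactification with simple normal crossing boundary $\Delta$. Let $\U\neq0$ be a rational VHS on $S$ with quasi-unipotent monodromy along $\Delta$. Take Deligne's extension whose residues have eigenvalues in $[0,1)$. The Hodge filtration extends to it by subbundles \cite{Sch}, and the graded pieces $E^q_\U$ form a logarithmic Higgs bundle. We put
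$$
b(\U)=\max\{q:\ E^q_\U\neq0\}.
$$

The Hodge filtration of Saito's mixed Hodge structure on $H^j(S,\U)$ is computed by the filtered logarithmic de Rham complex, whose spectral sequence degenerates at $E_1$ \cite[2.14 and 3.11]{Sa}. In terms of the Higgs complex, as in \cite[\S2]{MSYZ}, this reads
\begin{equation}\label{higgs}
\Gr_F^PH^j(S,\U)\cong\mathbb H^j\bigl(\bar S,\
E^P_\U\to E^{P-1}_\U\otimes\Omega^1_{\bar S}(\log\Delta)\to\cdots\to
E^{P-d}_\U\otimes\Omega^d_{\bar S}(\log\Delta)\bigr).
\end{equation}

For the rest of this section, $X$ is a smooth variety with an integral VHS $\V$ whose period map has discrete fibers and whose monodromy is trivial modulo $3$. By the monodromy theorem, the restriction of $\V$ to any smooth subvariety has unipotent monodromy at infinity. Put
$$
\W=\bigotimes_q\ \bigwedge\nolimits^{\rank F^q}\V,
$$
where $F^q$ runs through the distinct non-zero steps of the Hodge filtration. The last non-zero step of the Hodge filtration of $\W$ is the line bundle $\sL=\bigotimes_q\det F^q$. Let $w$ be its index. In a local flat frame, $\sL$ defines a map to projective space. This is the period map followed by the Pl\"ucker and Segre embeddings, so it has discrete fibers.

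\begin{lemma}\label{top piece}
Let $S\subset X$ be a smooth quasi-projective locally closed subvariety of dimension $d$, and let $\U$ be as above.
\begin{itemize}
\item[(i)] If $p>b(\U)+d$, then $\Gr_F^{p+kw}H^j(S,\U\otimes\W^{\otimes k})=0$ for all $j$ and all $k\geq0$.
\item[(ii)] If $p=b(\U)+d$, there is a constant $c>0$ such that, as $k\to\infty$,
$$
\dim\Gr_F^{p+kw}H^j(S,\U\otimes\W^{\otimes k})=
\begin{cases}
ck^d+o(k^d),& j=d,\\
o(k^d),& j\neq d.
\end{cases}
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar\sL=E^w_{\W|_S}$ be the extension of $\sL|_S$ to $\bar S$. The residues of $\W|_S$ are nilpotent, so the extension of $\U\otimes\W^{\otimes k}$ is the filtered tensor product of the extensions. Its Hodge bundles vanish above the index $b(\U)+kw$, and the one of this index is $E_\U^{b(\U)}\otimes\bar\sL^k$. In case (i) the complex in \eqref{higgs} is therefore zero. In case (ii) only its last term remains, and the space in question is
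$$
H^{j-d}\bigl(\bar S,\ \Omega^d_{\bar S}(\log\Delta)\otimes E_\U^{b(\U)}\otimes\bar\sL^k\bigr).
$$

The line bundle $\bar\sL$ is nef by the semipositivity theorem (see \cite{FFS}). By Griffiths' curvature formula, the Chern form of the Hodge metric on $\sL|_S$ is semi-positive, and it is positive wherever the map from $S$ to projective space is an immersion. This happens on a dense open subset, because the fibers are discrete. By \cite[Corollary 5.23]{CKS}, the intersection number $(\bar\sL^d)$ is the integral over $S$ of the $d$-th power of this form. Thus $(\bar\sL^d)>0$.

Now (ii) follows from the asymptotic Riemann--Roch theorem for nef line bundles \cite[1.4.40 and 1.4.41]{La}, with $c=\rank E_\U^{b(\U)}\cdot(\bar\sL^d)/d!$.
\end{proof}

Let $D^b\MHM(X)$ be the bounded derived category of algebraic mixed Hodge modules on $X$, with the functors of \cite[\S4]{Sa}.

\begin{theorem}\label{nonvanishing}
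Let $\sK\in D^b\MHM(X)$ be non-zero. Then there is an integer $j$ such that $H^j(X,\sK\otimes\W^{\otimes k})\neq0$ for all large $k$.
\end{theorem}

\begin{proof}
Choose closed algebraic subsets $X=X_n\supset\cdots\supset X_0\supset X_{-1}=\emptyset$ such that $X_e-X_{e-1}$ is empty or smooth and affine of pure dimension $e$. We call the connected components of these differences strata, and write $i_S:S\to X$ for their inclusions. By descending induction on $e$, we can arrange that each $\sK_S=i_S^!\sK$ has locally constant cohomology sheaves $\sH^a\sK_S$. These are admissible variations of mixed Hodge structure \cite[3.27]{Sa}. The localization triangles exhibit $\sK$ as a successive extension of the objects
\begin{equation}\label{layers}
\bigoplus_{\dim S=e}i_{S*}\sK_S,\qquad 0\leq e\leq n.
\end{equation}

Call the non-zero pure variations $\Gr^W_l\sH^a\sK_S$ the \emph{constituents} on $S$. There are finitely many constituents, and at least one because $\sK\neq0$. Let $p$ be the maximum of $b(\U)+\dim S$ over all strata $S$ and all constituents $\U$ on $S$. Let $d$ be the largest dimension of a stratum on which this maximum is attained. A constituent $\U$ on $S$ is \emph{leading} if $\dim S=d$ and $b(\U)+d=p$.

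For a complex $\sN$ of mixed Hodge modules on a locally closed subvariety $T\subset X$, put
$$
h^j_k(T,\sN)=\dim\Gr_F^{p+kw}H^j(T,\sN\otimes\W^{\otimes k}).
$$
Since $\Gr_F^{p+kw}$ is exact on mixed Hodge structures, distinguished triangles give long exact sequences of the spaces measured here.

Let $\U$ be a constituent on $S$ which is not leading. Then either $b(\U)+\dim S<p$, or equality holds and $\dim S<d$. In both cases Lemma \ref{top piece} gives $h^j_k(S,\U)=o(k^d)$ for all $j$. For a leading constituent the same holds for $j\neq d$, while $h^d_k(S,\U)=c(\U)k^d+o(k^d)$ with $c(\U)>0$. Let $c(S,a)$ be the sum of the $c(\U)$ over the leading constituents of $\sH^a\sK_S$. The long exact sequences of the weight filtration give
$$
h^j_k(S,\sH^a\sK_S)=
\begin{cases}
c(S,a)k^d+o(k^d),& j=d,\\
o(k^d),& j\neq d.
\end{cases}
$$

Next apply $\Gr_F^{p+kw}$ to the spectral sequence of mixed Hodge structures
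$$
H^j(S,\sH^a\sK_S\otimes\W^{\otimes k})\Longrightarrow H^{j+a}(S,\sK_S\otimes\W^{\otimes k}).
$$
The number of its non-zero terms is bounded independently of $k$. Every differential has its source or its target outside the column $j=d$, and so has rank $o(k^d)$. Hence
$$
h^{a+d}_k(S,\sK_S)=c(S,a)k^d+o(k^d)\qquad\text{for all } a.
$$

By the projection formula, this number is also $h_k^{a+d}(X,i_{S*}\sK_S)$. So the objects \eqref{layers} with $e\neq d$ contribute $o(k^d)$ in every degree, and
$$
h^{a+d}_k(X,\sK)=\Bigl(\sum_{\dim S=d}c(S,a)\Bigr)k^d+o(k^d).
$$
A leading constituent exists, so the coefficient is positive for some $a$.
\end{proof}

\section{A Whitehead theorem for varieties with a period map}\label{whitehead}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $n=\dim X$, and write $Y_x$ for the fiber over $x\in X$.

{\bf Step 1}: The direct image. Let $\sK\in D^b\MHM(X)$ be a cone of $\Q_X\to Rf_*\Q_Y$. By the hypothesis and the projection formula, $H^*(X,\sK\otimes\LL)=0$ for every local system $\LL$. Let $q:X'\to X$ be a connected finite \'etale cover on which the monodromy of the VHS is trivial modulo $3$, and form $\W$ on $X'$ as in \S\ref{higgs cohomology}. For all $k$ we have
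$$
H^*(X',q^*\sK\otimes\W^{\otimes k})=H^*(X,\sK\otimes q_*\W^{\otimes k})=0.
$$
Theorem \ref{nonvanishing} gives $q^*\sK=0$. Thus $Rf_*\Q_Y=\Q_X$.

{\bf Step 2}: Surjectivity. Let $\omega_Y$ be the topological dualizing complex of $Y$. Verdier duality turns Step 1 into $Rf_!\omega_Y\cong\Q_X[2n]$. By base change,
\begin{equation}\label{fiber}
R\Gamma_c(Y_x,\omega_Y|_{Y_x})\cong\Q[2n]\qquad\text{for every } x\in X.
\end{equation}
In particular no fiber is empty.

{\bf Step 3}: If $\dim Y\leq n$, then $f$ is proper. By Step 2, $\dim Y=n$. Let $\nu:Y'\to Y$ be the normalization and $f'=f\circ\nu$. The complex $\omega_Y$ has no cohomology below degree $-2n$, and $\sH^{-2n}\omega_Y=\nu_*\Q_{Y'}$, since the top local homology group at a point has the local branches as a basis. So \eqref{fiber} gives $H^0_c(Y'_x,\Q)=\Q$. This means that every fiber of $f'$ has exactly one compact connected component.

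The general fiber is finite, hence a single point, and so $f'$ is birational. Embed $Y'$ as an open subset of a normal variety $\bar Y$ which is proper over $X$. The fibers $\bar Y_x$ are connected by Zariski's main theorem. The compact component of $Y'_x$ is open and closed in $\bar Y_x$, so it is all of $\bar Y_x$. Hence $Y'=\bar Y$. Thus $f'$ is proper, and so is $f$.

{\bf Step 4}: If $f$ is proper, it is an isomorphism. By Step 1 and proper base change, $Y_x$ has the rational cohomology of a point. A complete algebraic set of dimension $e$ has non-zero cohomology in degree $2e$. So every fiber is a point. Then $f$ is finite and birational, and it is an isomorphism because $X$ is normal.
\end{proof}

\section{The variation of Hodge structure attached to the lattice}\label{variation}

Let $Y$ be a normal variety with $\pi_1(Y)=\Gamma$. By Chow's lemma and resolution of singularities, there is a projective birational morphism $\pi:Z\to Y$ with $Z$ smooth and quasi-projective. Its fibers $Z_y$ are connected. Consequently $\pi_1(Z)\to\Gamma$ is surjective, and a local system on $Z$ which is trivial on all fibers comes from $Y$.

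In this section $\Gamma$ is not exceptional and the index $i$ is fixed. Put $\fh=\fg_i$ if $\fg_i$ has a complex structure, and $\fh=\fg_i\otimes\C$ otherwise. Then $\fh$ is a complex simple Lie algebra. It defines a flat bundle of Lie algebras $(H,\nabla)$ on $Z$, which is irreducible by Proposition \ref{lattices}, (i). Let $h$ be the metric given by Theorem \ref{harmonic}.

The next proposition uses Simpson's argument that rigid local systems are variations of Hodge structure \cite[\S4]{Si2}. Here rigidity is known only on $Y$, so we have to check that the deformation descends.

\begin{proposition}\label{grading}
There is an orthogonal $d_h$-parallel decomposition $H=\bigoplus_{p\in\Z}H^p$ with $[H^p,H^q]\subset H^{p+q}$, such that $\theta$ takes values in $\ad H^{-1}$. The $p$ with $H^p\neq0$ form an interval containing $0$.
\end{proposition}

\begin{proof}
For $|t|=1$ the connection $\nabla_t=d_h+t\theta+t^{-1}\theta^\dagger$ is flat, and $h$ is a tame pluriharmonic metric for it. The bracket is a flat section of $\Hom(H\otimes H,H)$, so it is annihilated by $d_h$, $\theta$ and $\theta^\dagger$. Thus $\theta$ takes values in the derivations of $H$, which are inner, and $\nabla_t$ has monodromy in $\Aut(\fh)$.

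{\bf Step 1}: Descent to $Y$. Let $T\to Z_y$ be the disjoint union of resolutions of the components of a fiber. The local system defined by $\nabla$ is trivial on $T$. The squared norm of a flat section is plurisubharmonic, hence constant on each component of $T$. So $h$ is flat on $T$, and
\begin{equation}\label{vertical}
\theta|_T=0,\qquad \nabla_t|_T=d_h|_T=\nabla|_T.
\end{equation}
Every loop in $Z_y$ is homotopic to a semi-algebraic one, and such a loop can be cut into finitely many paths which lift to $T$. Therefore $\nabla_t$ has the same monodromy on $Z_y$ as $\nabla$, namely the trivial one. We obtain a continuous family of homomorphisms $\rho_t:\Gamma\to\Aut(\fh)$. Since $H^1(\Gamma,\fh)=0$, Weil's criterion \cite{We} shows that $\rho_t$ is conjugate to $\rho_1$ in $\Aut(\fh)$ for $t$ near $1$. Fix such a $t$ which is not a root of unity.

{\bf Step 2}: The residues. Let $\sqrt{-1}\,a_j$, with $a_j\in\R$, be the eigenvalues of the residue of $\theta$ along a boundary component. The local monodromies of $\nabla$ and $\nabla_t$ are conjugate. By Proposition \ref{table}, the multisets $\{a_j\}$ and $\{a_j\operatorname{Re}t\}$ coincide. As $|\operatorname{Re}t|<1$, all $a_j$ vanish. So $h$ is pure imaginary for $\nabla_t$ too.

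{\bf Step 3}: The decomposition. Let $\varphi:(H,\nabla)\to(H,\nabla_t)$ be an isomorphism of flat bundles of Lie algebras. By the uniqueness in Theorem \ref{harmonic}, $\varphi$ preserves $h$ up to a constant. Hence $\varphi$ is $d_h$-parallel, $\varphi\theta=t\theta\varphi$, and $\varphi\theta^\dagger=t^{-1}\theta^\dagger\varphi$. The eigenbundles of $\varphi$ form an orthogonal $d_h$-parallel decomposition. The operators $\theta$ and $\theta^\dagger$ multiply the eigenvalue by $t$ and $t^{-1}$ respectively.

A maximal string of eigenvalues $\mu,\mu t,\ldots,\mu t^l$ therefore defines a flat subbundle, which is all of $H$ by irreducibility. As the bracket is non-zero, some product of two eigenvalues is an eigenvalue. So $\mu$ is a power of $t$. Let $H^p$ be the eigenbundle for $t^{-p}$. It remains to see that $H^0\neq0$. The derivation defining the grading is $\ad\xi$ for some $\xi\in H^0$, and $\xi=0$ only if $H=H^0$.
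\end{proof}

Let $\vartheta$ be the involution of $H$ acting on $H^p$ by $(-1)^p$, and let $\kappa$ be the Killing form.

\begin{lemma}\label{cartan}
The algebra $\fg_i$ has no complex structure. Complex conjugation $\sigma$ with respect to $\fg_i$ exchanges $H^p$ and $H^{-p}$, and at each point $\vartheta$ is a Cartan involution of $\fg_i$.
\end{lemma}

\begin{proof}
The operator $\theta+\theta^\dagger$ is self-adjoint and anticommutes with $\vartheta$. So the non-degenerate Hermitian form $Q(x,y)=h(\vartheta x,y)$ is flat. By Zariski density it is invariant under $G_i$. If $\fg_i$ were complex, both $\ad x$ and $\sqrt{-1}\ad x$ would be skew-Hermitian for $Q$, for every $x\in\fg_i$. This would force $\ad x=0$.

So $\fh=\fg_i\otimes\C$. By Schur's lemma, $Q(x,y)$ is a real multiple of $\kappa(x,\sigma y)$. The $H^p$ are $Q$-orthogonal, and $\kappa$ pairs $H^p$ with $H^{-p}$. Hence $\sigma H^p=H^{-p}$. It follows that $\vartheta$ preserves $\fg_i$ and that $\kappa(\vartheta x,y)$ is definite on $\fg_i$. For a non-zero $x\in\fg_i$ fixed by $\vartheta$, the operator $\ad x$ is skew for this form, so $\kappa(x,x)<0$. The form is thus negative definite.
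\end{proof}

Let $\tilde Y$ be the universal cover of $Y$ and $\hat Z=Z\times_Y\tilde Y$, a connected manifold. We view $D_i$ as the space of Cartan involutions of $\fg_i$. Then $\vartheta$ defines a $\Gamma$-equivariant map
$$
\psi_i:\hat Z\longrightarrow D_i.
$$
For $z\in\hat Z$, let $\fa_{i,z}\subset H_z^{-1}$ be the image of the tangent space under $\theta$, where we identify $H$ with $\ad H$. This is an abelian subspace, since $\theta\wedge\theta=0$.

\begin{lemma}\label{period map}
The map $\psi_i$ is real analytic and constant on the fibers of $\hat Z\to\tilde Y$. Its real rank at $z$ is $2\dim_\C\fa_{i,z}$. If $H^2=0$, then $D_i$ is Hermitian, and $\psi_i$ is holomorphic for one of its two invariant complex structures.
\end{lemma}

\begin{proof}
The filtration $F^p=\bigoplus_{q\geq p}H^q$ is preserved by $\nabla^{0,1}$, and $H^p=F^p\cap\sigma F^{-p}$. So $\psi_i$ is real analytic. It is constant on the connected fibers by \eqref{vertical}.

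The tangent space of $D_i$ at $\vartheta$ is identified with the $(-1)$-eigenspace of $\vartheta$ in $\fg_i$ by $x\mapsto[\ad x,\vartheta]$. Since $\nabla\vartheta=[\theta+\theta^\dagger,\vartheta]$, we have
$$
d\psi_i(v)=\theta(v)+\theta^\dagger(v).
$$
This vanishes exactly when $\theta(v)=0$, which gives the rank.

If $H^2=0$, then $H=H^{-1}\oplus H^0\oplus H^1$ by Proposition \ref{grading} and Lemma \ref{cartan}. The decomposition $H^{-1}\oplus H^1$ of the complexified tangent space is invariant under the isotropy algebra $H^0$. So $D_i$ is Hermitian, and $H^{-1}_z$ is the $(1,0)$-space of one of the two invariant complex structures. By connectedness this structure does not depend on $z$. As $\theta(v)$ is complex linear in $v$, the map $\psi_i$ is holomorphic.
\end{proof}

\section{Abelian subspaces and the real rank}\label{abelian}

Bounds for abelian subspaces go back to \cite{CT} and, for period domains, to \cite{CKT}. We need one whose defect exceeds the real rank, and it has a proof without case distinctions.

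Let $\fh$ be a complex simple Lie algebra. Let $\fh=\fk\oplus\fp$ be the complexified Cartan decomposition of a non-compact real form of real rank $r$. Recall that $\fp$ is a faithful $\fk$-module, and that it is either irreducible or the sum of two non-isomorphic irreducible modules dual to each other.

\begin{lemma}\label{rank}
For every non-zero $y\in\fk$, the alternating form $\omega_y(x,x')=\kappa(y,[x,x'])$ on $\fp$ has rank at least $2r$.
\end{lemma}

\begin{proof}
Let $K\subset\Aut(\fh)$ be the connected group with Lie algebra $\fk$, and let $\fb$ be the linear span of the orbit $Ky$. This is a non-zero ideal of $\fk$, so its centralizer in $\fp$ is a submodule. If this submodule were non-zero, $\fb$ would act trivially on an irreducible summand and on its dual, hence on $\fp$. So the centralizer is zero.

Let $\fc\subset\fp$ be a Cartan subspace; it has dimension $r$. Decompose $\fh$ into weight spaces $\fh_\beta$ for $\fc$, and let $\Sigma$ be the set of weights $\beta$ for which $\fb$ has non-zero projection to $\fh_\beta$. The orbit $Ky$ is irreducible and spans $\fb$. Hence it contains an element whose components in $\fh_\beta$ are non-zero for all $\beta\in\Sigma$. The rank of $\omega_y$ is constant on the orbit, so we may assume that $y$ is such an element.

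If $x\in\fc$ commutes with $y$, then $\beta(x)=0$ for all $\beta\in\Sigma$. So $x$ centralizes $\fb$, and $x=0$. The radical of $\omega_y$ is the centralizer of $y$ in $\fp$. Thus $\fc$ is an isotropic subspace which meets the radical trivially, and $\rank\omega_y\geq2\dim\fc$.
\end{proof}

\begin{proposition}\label{bound}
Let $\fh=\bigoplus_{p\in\Z}\fh^p$ be a grading with even part $\fk$ and odd part $\fp$, and let $\fa\subset\fh^{-1}$ be an abelian subspace. Then $2\dim\fa\leq\dim\fp$. If $\fh^2\neq0$, then
$$
2\dim\fa\leq\dim\fp-2r.
$$
\end{proposition}

\begin{proof}
Let $\fp^+$ be the sum of the $\fh^p$ with $p$ odd and positive. Since $\kappa$ pairs $\fh^p$ with $\fh^{-p}$, we have $\dim\fa\leq\dim\fp^+=\frac12\dim\fp$.

Now take a non-zero $y\in\fh^2$. The linear form $\kappa(y,\cdot)$ vanishes on $\fh^p$ for $p\neq-2$. We have $[\fa,\fa]=0$, while $[\fa,\fp^+]$ and $[\fp^+,\fp^+]$ lie in non-negative degrees. So $\fa\oplus\fp^+$ is isotropic for $\omega_y$, and Lemma \ref{rank} gives
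$$
\dim\fa+\tfrac12\dim\fp\ \leq\ \dim\fp-\tfrac12\rank\omega_y\ \leq\ \dim\fp-r .
$$
This is the second inequality.
\end{proof}

\section{The algebraic models of a locally symmetric space}\label{final}

We first dispose of cusped hyperbolic three-manifolds, where local rigidity fails.

\begin{lemma}\label{kleinian}
A torsion-free non-uniform lattice $\Gamma\subset PSL_2(\C)$ is not the fundamental group of a normal variety.
\end{lemma}

\begin{proof}
Suppose that $\Gamma=\pi_1(Y)$. Take $\pi:Z\to Y$ as in \S\ref{variation}, and let $\rho:\pi_1(Z)\to PSL_2(\C)$ be the induced representation. It lifts to $SL_2(\C)$ by \cite{Cu}. By Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT}, a Zariski dense representation of $\pi_1(Z)$ in $SL_2(\C)$ comes projectively either from an orbicurve, or from a tautological local system on a polydisc Shimura orbifold. In the second case the projective image lies in a real form of $PSL_2(\C)$, which Proposition \ref{lattices}, (i) excludes.

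So $\rho$ comes from a representation of the fundamental group of an orbicurve. Choose a torsion-free subgroup of finite index in the image of the latter, and pass to the corresponding finite covers of $Y$, $Z$ and the orbicurve. We may then assume that $\rho=\rho'\circ g_*$, where $g:Z\to C$ is a morphism to a smooth curve and $\rho'$ is a representation of $\pi_1(C)$.

No component of a fiber of $\pi$ dominates $C$. Otherwise $\rho'$ would be trivial on a subgroup of finite index. So $g$ factors through $Y$, and the composite $\Gamma\to\pi_1(C)\to PSL_2(\C)$ is the inclusion. Thus $\Gamma$ embeds in $\pi_1(C)$. This is impossible, because $\Gamma$ is non-abelian and contains $\Z^2$.
\end{proof}

The next proof compares the rank of a pluriharmonic map with the cohomology of its target, as in \cite{CT}. The cohomological dimension takes the place of the fundamental class.

\begin{proposition}\label{holomorphic}
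Assume that $\Gamma$ is not exceptional. Let $Y$ be a normal variety and $\alpha:Y\to M$ a homotopy equivalence. Then $D$ is Hermitian, and $\alpha$ is homotopic to a morphism $f:Y\to X_J$ for some $J$.
\end{proposition}

\begin{proof}
Identify $\pi_1(Y)$ with $\Gamma$ by means of $\alpha$. By Lemma \ref{period map}, $(\psi_1,\ldots,\psi_s)$ descends to a continuous equivariant map $\tilde Y\to D$, and so to a continuous map $f:Y\to M$. It is homotopic to $\alpha$, since $M$ is aspherical. The composite $f\circ\pi$ is real analytic. Let $e$ be its maximal real rank.

We claim that $\cd\Gamma\leq e$. Choose a finite complex $P$ and a homotopy equivalence $P\to Y$. As $\pi$ is proper and surjective, the image of $P$ lies in $\pi(Z_0)$, where $Z_0\subset Z$ is a finite union of closed coordinate balls. The set $A=f(\pi(Z_0))$ is compact and subanalytic of dimension at most $e$. Hence it is a finite polyhedron of dimension at most $e$. The homotopy equivalence $P\to M$ factors through $A$, so the cohomology of $M$ with arbitrary local coefficients injects into that of $A$. This proves the claim.

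Suppose that $H^2\neq0$ in the grading attached to some index $i$. Lemma \ref{period map} and Proposition \ref{bound} give
$$
\cd\Gamma\ \leq\ e\ \leq\ \max_z\sum_{j=1}^s2\dim\fa_{j,z}\ \leq\ N-2r_i.
$$
As $r_i\geq1$, this contradicts Proposition \ref{lattices}, (iii). So $H^2=0$ for all $i$. By Lemma \ref{period map}, $D$ is Hermitian and $f\circ\pi:Z\to X_J$ is holomorphic for some $J$. It is algebraic by Proposition \ref{varieties}. Since $\pi$ is proper and $\pi_*\sO_Z=\sO_Y$, the map $f$ is a morphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $D$ is Hermitian, then $M$ is a smooth quasi-projective variety. This is classical in dimension one, and otherwise part of Proposition \ref{varieties}. Conversely, let $M$ be homotopy equivalent to a normal variety. If $\Gamma$ is not exceptional, apply Proposition \ref{holomorphic}. If it is exceptional, Lemma \ref{kleinian} leaves only $G=PSL_2(\R)$, and $D$ is the upper half plane.
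\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} and Corollary \ref{cor}]
Here $\Gamma$ is not exceptional, so $J$ and $f$ exist by Proposition \ref{holomorphic}. Being a homotopy equivalence, $f$ induces isomorphisms on cohomology with all local coefficients. By Proposition \ref{varieties}, Theorem \ref{thm3} applies. It gives (iii) and the first assertion of (ii). If $Y$ is smooth of dimension $m$, then $\omega_Y=\Q_Y[2m]$, and \eqref{fiber} gives the second assertion of (ii).

To prove uniqueness, let $f':Y\to X_{J'}$ be another morphism homotopic to $\alpha$. Each local system $\fg_i$ on $X_{J'}$ underlies a VHS, whose Hodge metric at a point is $-\kappa(\vartheta x,\sigma y)$, with $\vartheta$ the Cartan involution at that point. The pull-back of this metric to $Z$ is pluriharmonic with nilpotent Higgs field, hence tame and pure imaginary. By Theorem \ref{harmonic} it is a constant multiple of $h$. So $f$ and $f'$ define the same Cartan involutions, and $f'=f$ as maps to $M$. As $f$ is surjective, no $\psi_i$ is constant. Hence no $\psi_i$ is both holomorphic and antiholomorphic, and $J'=J$.

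Finally, a variety homeomorphic to $M$ has dimension $n$, so the corollary follows from (iii).
\end{proof}

\end{document}
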